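\documentclass{amsart}

\usepackage{amssymb}

\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\In}{In}
\DeclareMathOperator{\inte}{int}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EG}{\underline{E}\Gamma}
\newcommand{\CI}{\langle\mathcal{CI}\rangle}
\newcommand{\D}{\mathsf{D}}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{theo}[lem]{Theorem}
\newtheorem{coro}[lem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}

\begin{document}
\title[Split injectivity without conditions on fixed sets]{Split Injectivity of the Baum-Connes Assembly Map without Conditions on Fixed Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Tensor powers in equivariant $KK$-theory are used to show that a discrete group has a $\gamma$-element if it acts properly and cocompactly on a space with an equivariant contractible compactification that is small at infinity. Nothing is assumed about the fixed sets of finite subgroups. An example shows that the equivariance of the compactification cannot be dropped.
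\end{abstract}

\maketitle

\section{Introduction}

In~\cite{ros}, Rosenthal proved that the Baum-Connes map
\[ \mu_A: K^{top}_*(\Gamma;A)\to K_*(A\rtimes_r\Gamma) \]
is split injective for $A=\CC$ under the following assumptions. The universal proper $\Gamma$-space $\EG$ is a finite $\Gamma$-CW complex, it has a metrizable equivariant compactification $X$ that is small at infinity, and for every finite subgroup $H$ the fixed set $X^H$ is contractible and contains $(\EG)^H$ as a dense subset. This followed work of Carlsson and Pedersen~\cite{cp} and of Higson~\cite{higson}. The strongest theorem of this kind known to us is due to Emerson and Meyer~\cite{em1,em2}. Assuming that $X$ is $H$-equivariantly contractible for every finite $H$, they construct a $\gamma$-element, which splits $\mu_A$ naturally for all $A$. Some assumption on $\Gamma$ is necessary, since a recent preprint~\cite{openai} gives a finitely generated group for which $\mu_\CC$ is not injective. Our aim is to remove every assumption that involves finite subgroups, and then to decide whether equivariance can be removed as well.

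Call a compact space {\it acyclic} if its reduced integral \v{C}ech cohomology and its reduced complex $K$-theory vanish. Contractible compact spaces are acyclic. The main theorem is the following.

\begin{thmA}
Let $\Gamma$ be a countable group acting properly and cocompactly on a non-empty locally compact space $E$. Assume that $E$ is an open subset of a compact Hausdorff space $X$ such that
\begin{enumerate}
\item[1.] the action of $\Gamma$ extends to $X$;
\item[2.] $X$ is acyclic;
\item[3.] $X$ is small at infinity: given a compact set $K\subset E$ and an open cover of $X$, all but finitely many translates $gK$ lie in a member of the cover.
\end{enumerate}
Then $\Gamma$ has a $\gamma$-element. In particular, $\mu_A$ is split injective, naturally in the separable $\Gamma$-$C^*$-algebra $A$.
\end{thmA}

The space $E$ need not be a model for $\EG$, the space $X$ need not be metrizable, and the fixed sets $X^H$ may be empty.

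The earlier proofs treat the finite subgroups one at a time, and this is where the fixed sets enter. We first make the torsion invisible by using coefficients in the space of linear orders on $\Gamma$, on which finite subgroups act freely. This produces a class $\eta\in KK^\Gamma(\CC,B)$ that is split once the action is forgotten. We then recover the torsion by passing to a tensor power of $\eta$. If a finite group permutes the factors freely, the power of a non-equivariant splitting is an equivariant splitting. This is the principle behind the Evens norm in group cohomology.

The same method removes the finite subgroups from the descent principle of~\cite{em1}. There the next statement is proved for torsion free groups, while groups with torsion require one equivariant co-assembly map for each finite subgroup.

\begin{thmB}
Suppose that $\EG$ is a finite $\Gamma$-CW complex. Then $\Gamma$ has a $\gamma$-element if and only if the non-equivariant coarse co-assembly map of $\Gamma$ is an isomorphism. In particular, $\Gamma$ has a $\gamma$-element if it is quasi-isometric to a finitely generated group that has one.
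\end{thmB}

One would most like to delete condition 1, so that the theorem would cover all groups with a $\mathcal{Z}$-structure in the sense of Bestvina~\cite{bestvina}. This is impossible.

\begin{thmC}
Every group $G$ with a finite classifying space is a retract of the fundamental group $\Gamma$ of a closed aspherical manifold whose universal cover is the interior of a closed ball $X$ satisfying condition 3. For a suitable $G$, there is a separable $\Gamma$-$C^*$-algebra $A$ for which $\mu_A$ is not split injective.
\end{thmC}

The resulting group has a $\mathcal{Z}$-structure but no equivariant one. It also gives a negative answer to a question of Engel, Wulff and Zeidler~\cite{ewz}. For $A=\CC$ we do not decide whether condition 1 is needed. We show instead that deleting it from Rosenthal's theorem for torsion free groups is equivalent to proving split injectivity for all groups with a finite classifying space.

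Section 2 recalls the description of the assembly map due to Meyer and Nest. Section 3 contains the tensor power argument and a finiteness result, which relies on the Conner Conjecture. Theorems A and B are proven in Section 4, and Theorem C in Section 5.

\section{Preliminaries}

\subsection{Equivariant $KK$-Theory}

For a countable group $G$, let $KK^G$ be the Kasparov category of separable $G$-$C^*$-algebras. Morphisms are composed from right to left, $\otimes$ is the minimal tensor product, and $\rtimes$ is the full crossed product.

A homotopy invariant, stable, split exact functor from separable $G$-$C^*$-algebras to an additive category factors through $KK^G$~\cite{meyer}. Moreover, $KK^G$ is the localization of the category of separable $G$-$C^*$-algebras at the $KK^G$-equivalences~\cite[\S2]{bel}. Hence a transformation between functors on $KK^G$ is natural as soon as it is natural for $*$-homomorphisms.

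The following facts are from~\cite{mn}. The category $KK^G$ is triangulated and has countable direct sums. An extension that is {\it semisplit}, meaning that it has an equivariant completely positive contractive section, gives an exact triangle. Every exact triangle is isomorphic to a mapping cone triangle. Induction $\Ind_H^G$ is left adjoint to restriction, and their composite is $C_0(G/H)\otimes -$.

\subsection{The Baum-Connes Assembly Map}

An object of $KK^G$ is {\it weakly contractible} if it vanishes in $KK^H$ for every finite $H\leq G$. Let $\CI$ be the localizing subcategory generated by the algebras induced from finite subgroups. These two classes are tensor ideals, and their intersection is zero. By~\cite{mn} there is an exact triangle
\[ P\xrightarrow{\ \D\ }\CC\to N\to P[1], \]
unique up to isomorphism, with $P\in\CI$ and $N$ weakly contractible. For $B\in\CI$ we have $N\otimes B\cong 0$, so $\D\otimes 1_B$ is invertible. The assembly map $\mu_A$ is isomorphic to
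\[ \D_*:K_*((P\otimes A)\rtimes_r G)\to K_*(A\rtimes_r G). \]

The group {\it has a $\gamma$-element} if $\D$ has a left inverse. Such a left inverse splits $\mu_A$ naturally in $A$, and it exists if $KK^G_*(N,P)=0$. For groups with a finite dimensional $\underline{E}G$, this notion agrees with the one used in Kasparov's Dirac-dual Dirac method~\cite{em1}.

The next lemma is known (compare~\cite{em1}). We include a proof.

\begin{lem}\label{length}
If $\Gamma$ has a finite dimensional $\EG$, then $P$ lies in the triangulated subcategory of $KK^\Gamma$ generated by the algebras $C_0(S)$, where $S$ is a countable $\Gamma$-set with finite stabilizers. If $\EG$ is finite, then the sets $S=\Gamma/H$ suffice.
\end{lem}

\begin{proof}
Choose a countable model of dimension $n$, and let $Q_j=C_0(S_j)$, where $S_j$ is the set of $j$-cells. A map $\phi:S\to S'$ of $\Gamma$-sets gives a morphism $C_0(S)\to C_0(S')$ in $KK^\Gamma$, defined by the Hilbert module $\bigoplus_{s'}\ell^2(\phi^{-1}(s'))$. This construction is functorial and commutes with restriction to subgroups. The augmented Bredon chain complex of $\EG$ therefore gives a complex
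\[ 0\to Q_n\xrightarrow{\partial}\cdots\xrightarrow{\partial} Q_0\to\CC\to 0 \]
in $KK^\Gamma$. It is contractible in $KK^H$ for each finite $H$, because $\EG$ is $H$-contractible. So every functor $h=KK_*^\Gamma(\Ind_H^\Gamma A,-)$ with $H$ finite makes it exact.

Let $N_0=\CC$, and let $\pi_0:Q_0\to N_0$ be the augmentation. Suppose that $\pi_j:Q_j\to N_j$ satisfies $\pi_j\partial=0$ and that $h(Q_{j+1})\to h(Q_j)\to h(N_j)\to 0$ is exact for all $h$. Let $N_{j+1}\to Q_j$ be the fiber of $\pi_j$. Then $h(N_{j+1})=\ker h(\pi_j)$, and $\partial$ lifts to $\pi_{j+1}:Q_{j+1}\to N_{j+1}$. Since $Q_{j+2}$ is a sum of induced algebras, $\pi_{j+1}$ has the same two properties as $\pi_j$. In the end $h(N_{n+1})=0$ for all $h$, so $N_{n+1}$ is weakly contractible. The fiber of the composite $\CC\to N_{n+1}[n+1]$ of the connecting morphisms is an iterated extension of the $Q_j[j]$. By uniqueness it is $P$.
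\end{proof}

\subsection{Smallness at Infinity}

Condition 3 is equivalent to the fifth condition of~\cite{ros}, by the compactness of $X$. We use it in the following form. If $F$ is a continuous function from $X$ to a Banach space and $K\subset E$ is compact, then
\begin{equation}\label{small}
\sup_{x,x'\in K}\|F(gx)-F(gx')\|\to 0\qquad\text{as } g\to\infty \text{ in }\Gamma.
\end{equation}

Let $Z$ be the full simplex with vertex set $\Gamma$, barycentrically subdivided. It is a model for $\EG$. Choose $c\geq 0$ in $C_c(E)$ with $\sum_g c(g^{-1}x)=1$ for all $x$, and a point $x_0$ with $c(x_0)>0$. The formula $f(x)=\sum_g c(g^{-1}x)\,g$ defines an equivariant map $f:E\to Z$. Write $Z$ as an increasing union of $\Gamma$-finite subcomplexes $Z_1\subset Z_2\subset\cdots$, each a union of simplices of the undivided complex, with $f(E)\subset Z_1$. Then $f:E\to Z_r$ is proper. The map $g\mapsto f(gx_0)$ is equivariantly homotopic in $Z_1$ to the inclusion of the vertex set $\Gamma$.

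Let $Y=X-E$. Consider the pairs $(\phi,\psi|_Y)$ with $\phi\in C_b(Z_r)$ and $\psi\in C(X)$, such that $\phi(gz)-\psi(gx_0)\to 0$ as $g\to\infty$, uniformly for $z$ in compact sets. They form a unital $\Gamma$-$C^*$-algebra. By~\eqref{small}, every $\psi$ occurs, with $\phi(\sum t_g\,g)=\sum t_g\psi(gx_0)$. The spectrum of this algebra is therefore a compact $\Gamma$-space $\bar Z_r=Z_r\cup Y$. Again by~\eqref{small}, $\phi\circ f-\psi\in C_0(E)$ for every such pair. Thus $f$ extends to an equivariant map $X\to\bar Z_r$ that is the identity on $Y$.

\section{Key Facts}

\subsection{Tensor Powers}

Fix $k\geq 1$, and let $\Sigma_k$ be the symmetric group. Put $G=\Gamma\times\Sigma_k$ and $G_m=\Gamma\times\Sigma_m\times\Sigma_{k-m}$. If $A$ is a $\Gamma$-$C^*$-algebra, then $G$ acts on $A^{\otimes k}$, with $\Gamma$ acting diagonally and $\Sigma_k$ permuting the factors.

Power functors in $KK$-theory have been constructed by Chakraborty, Echterhoff, Kranz and Nishikawa~\cite{cekn}, using a filtration due to Izumi, by Bunke~\cite{bunke}, and in an equivariant setting by Nishikawa and Petrosyan~\cite{np}. We prove the version that we need along the lines of~\cite{cekn,bunke}.

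\begin{lem}\label{filtration}
Let $0\to I\to A\to Q\to 0$ be a semisplit extension of $\Gamma$-$C^*$-algebras. There are invariant ideals $A^{\otimes k}=J_0\supset\cdots\supset J_k=I^{\otimes k}$ and exact triangles in $KK^G$
\[ J_{m+1}\to J_m\to \Ind_{G_m}^G\big(I^{\otimes m}\otimes Q^{\otimes (k-m)}\big)\to J_{m+1}[1]. \]
\end{lem}

\begin{proof}
For $T\subset\{1,\dots,k\}$, let $A_T=I^{\otimes T}\otimes A^{\otimes T^c}$ and $Q_T=I^{\otimes T}\otimes Q^{\otimes T^c}$. Put $J_m=\sum_{|T|=m}A_T$. Tensor products preserve semisplit extensions, so $J_m/J_{m+1}=\bigoplus_{|T|=m}Q_T$, which is the induced algebra in the statement. The given section yields completely positive contractions $s_T:Q_T\to A_T$, which are permuted by $G$.

Let $M$ be the matrix algebra indexed by the subsets of size $m$. Let $J'\subset J_m\otimes M$ be the preimage of the full corner $\bigoplus_T Q_T\otimes e_{TT}$ of $(J_m/J_{m+1})\otimes M$. Then $J'$ is an invariant full hereditary subalgebra. The extension $J_{m+1}\otimes M\to J'\to\bigoplus_T Q_T$ is semisplit, with section $\bigoplus_T s_T\otimes e_{TT}$. Morita invariance gives the required triangle.
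\end{proof}

\begin{prop}\label{power}
The assignment $A\mapsto A^{\otimes k}$ induces a functor $KK^\Gamma\to KK^{G}$.
\end{prop}

\begin{proof}
Let $\phi$ be a $*$-homomorphism that is a $KK^\Gamma$-equivalence, and let $C$ be the mapping cone of $\phi^{\otimes k}$. It is enough to show that $C\cong 0$. By induction on $k$, the restriction of $C$ to $G_m$ vanishes for $0<m<k$. Hence $KK^G_*(-,C)$ vanishes on algebras induced from these subgroups.

The functor $F(A)=KK^G_*(A^{\otimes k},C)$ is homotopy invariant and stable. For a split extension, Lemma~\ref{filtration} gives $KK_*^G(J_1,C)\cong F(I)$, and the extension $J_1\to A^{\otimes k}\to Q^{\otimes k}$ is split. So $F$ is split exact, and it factors through $KK^\Gamma$. Thus $F(\phi)$ is an isomorphism. It follows that $KK^G_*(C,C)=0$.
\end{proof}

\begin{lem}\label{powerCI}
If $\Gamma$ has a finite dimensional $\EG$ and $B\in\CI$, then $B^{\otimes k}$ belongs to the subcategory $\CI$ of $KK^G$.
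\end{lem}

\begin{proof}
Consider the algebras $A$ with $A^{\otimes j}\in\CI\subset KK^{\Gamma\times\Sigma_j}$ for all $j\geq 1$. This class is closed under $KK^\Gamma$-equivalence by Proposition~\ref{power}. It is closed under tensoring with any algebra, and so under suspension. It is closed under semisplit extensions by Lemma~\ref{filtration}, because $\CI$ is preserved by induction and by inflation along a homomorphism with finite kernel. It is therefore closed under mapping cones. It contains $C_0(S)$ when $S$ has finite stabilizers. By Lemma~\ref{length} it contains $P$, and hence $B\cong P\otimes B$.
\end{proof}

\begin{theo}\label{criterion}
Suppose that $\Gamma$ has a finite dimensional $\EG$ and that its finite subgroups have bounded order. Let $B\in\CI$ and $\eta\in KK^\Gamma(\CC,B)$. If $\eta$ has a left inverse in non-equivariant $KK$-theory, then $\Gamma$ has a $\gamma$-element.
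\end{theo}

\begin{proof}
Let $k$ be a multiple of the order of every finite subgroup. For a finite $H\leq\Gamma$, choose a free action of $H$ on $\{1,\dots,k\}$, and let $\tilde H\leq G$ be the graph of the corresponding homomorphism $H\to\Sigma_k$. We claim that
\[ \eta^{\otimes k}\in KK^G(\CC,B^{\otimes k}) \]
has a left inverse in $KK^{\tilde H}$.

Choose an equivariant map $t:\{1,\dots,k\}\to H$. If $(A,\alpha)$ is a $\Gamma$-$C^*$-algebra, then the automorphism $\bigotimes_i\alpha_{t(i)}$ of $A^{\otimes k}$ carries the pure permutation action of $H$ to the action of $\tilde H$. It is natural in $A$, so it is natural for morphisms in $KK^\Gamma$. It therefore identifies the restriction of $\eta^{\otimes k}$ to $\tilde H$ with the $k$-th power of the non-equivariant class underlying $\eta$. By Proposition~\ref{power} for the trivial group, the $k$-th power of a left inverse of that class is a left inverse in $KK^H$. This proves the claim.

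By Lemma~\ref{length}, it now suffices to show that every $x\in KK_*^\Gamma(N,C_0(S))$ vanishes, where $S=\bigsqcup_i\Gamma/H_i$ with all $H_i$ finite. Let $\tilde S=\bigsqcup_i G/\tilde H_i$. The group $\Sigma_k$ acts freely on $\tilde S$, with quotient $S$. Let $\tilde x\in KK_*^G(N,C_0(\tilde S))$ be the composite of $x$ with the inclusion $C_0(S)\to C_0(\tilde S)$, where $\Sigma_k$ acts trivially on $N$ and $S$.

The morphism
\[ 1\otimes\eta^{\otimes k}:C_0(\tilde S)\to C_0(\tilde S)\otimes B^{\otimes k} \]
is the direct sum of the morphisms induced from the restrictions of $\eta^{\otimes k}$ to the $\tilde H_i$. By the claim it has a left inverse. On the other hand,
\[ (1\otimes\eta^{\otimes k})\circ\tilde x=(\tilde x\otimes 1)\circ(1_N\otimes\eta^{\otimes k}) \]
factors through $N\otimes B^{\otimes k}$. This object is zero in $KK^G$, by Lemma~\ref{powerCI} and because $N$ is weakly contractible for $G$. Hence $\tilde x=0$.

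Finally, apply the functor $-\rtimes\Sigma_k:KK^G\to KK^\Gamma$. Let $e\in C^*(\Sigma_k)$ be the averaging projection. The composite of $1\otimes e:N\to N\otimes C^*(\Sigma_k)$ with $\tilde x\rtimes\Sigma_k$ is $\iota\circ x$, where $\iota:C_0(S)\to C_0(\tilde S)\rtimes\Sigma_k$ is given by $a\mapsto ae$. Since $\Sigma_k$ acts freely, $\iota$ is the inclusion of a full invariant corner, so it is invertible in $KK^\Gamma$. Therefore $x=0$.
\end{proof}

\subsection{The Conner Conjecture and Finiteness}

The first two hypotheses of Theorem~\ref{criterion} are part of the setting of~\cite{ros}. In our generality they must be proven, and we need two known results.

The first is a case of the Conner Conjecture, also used in~\cite{ros}. If a finite group $H$ acts on a compact Hausdorff space $X$ whose reduced \v{C}ech cohomology vanishes, then the reduced \v{C}ech cohomology of $X/H$ vanishes~\cite[Theorem III.7.12]{bredon}.

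The second is due to L\"uck. A group $L$ satisfies $b(d)$ if every $\ZZ L$-module that is projective over all finite subgroups has projective dimension at most $d$. Suppose that the finite subgroups of $\Gamma$ have bounded order and that, for some fixed $d$, the group $N_\Gamma(H)/H$ satisfies $b(d)$ for every finite $H$. Then $\Gamma$ has a finite dimensional $\EG$~\cite[Theorem 1.10]{luck}.

\begin{prop}\label{finite}
Under the assumptions of Theorem A, the finite subgroups of $\Gamma$ have bounded order, and $\Gamma$ has a finite dimensional $\EG$.
\end{prop}

\begin{proof}
We first show that for each $r$ there is a $\Gamma$-chain map
\[ \sigma_r:C_*(Z_r)\to C_*(Z_1) \]
of simplicial chain complexes that preserves the augmentation.

For a locally compact $\Gamma$-space $T$, let $A^*(T)$ be the complex of compactly supported integral Alexander-Spanier cochains. If $H$ is finite, then $A^*(T)^H$ computes $H_c^*(T/H)$. Indeed, the $H$-invariant cochains form fine sheaves on $T/H$. These resolve the constant sheaf, because the usual contraction of the stalk at $x$ commutes with the stabilizer of $x$. Define
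\[ h^*(T)=H^*\big(\Hom_\Gamma(C_c^*(Z_1),A^*(T))\big), \]
where $C_c^*$ denotes finitely supported simplicial cochains. For compact $T$, define $\tilde h^*(T)$ in the same way with augmented cochains.

The complex $C_c^*(Z_1)$ is bounded, and its terms are finite sums of modules $\ZZ[\Gamma/H]$ with $H$ finite. So $\Hom_\Gamma(C_c^*(Z_1),-)$ turns a chain map into a quasi-isomorphism if that map is a quasi-isomorphism on $H$-invariants for all finite $H$. This has the following consequences.
\begin{enumerate}
\item[(i)] The functor $h^*$ is invariant under proper equivariant homotopies, and compact pairs give natural long exact sequences.
\item[(ii)] $\tilde h^*(X)=0$, by the Conner Conjecture.
\item[(iii)] By the usual comparison of Alexander-Spanier and simplicial cochains, $h^0(Z_r)$ is the group of homotopy classes of $\Gamma$-chain maps $C_c^*(Z_1)\to C_c^*(Z_r)$. After transposing, these are the $\Gamma$-chain maps $C_*(Z_r)\to C_*(Z_1)$. The same holds with the vertex set $\Gamma$ in place of $Z_r$.
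\end{enumerate}
By (i) and (ii), the connecting map $\tilde h^{-1}(Y)\to h^0(E)$ is onto. Since $f$ extends to $(X,Y)\to(\bar Z_r,Y)$, it factors through $f^*:h^0(Z_r)\to h^0(E)$. Hence there is $\sigma_r\in h^0(Z_r)$ that has the same image in $h^0(E)$ as the identity in $h^0(Z_1)$. Restricting to the orbit of $x_0$, we find that $\sigma_r$ sends each vertex $g\in\Gamma$ to a chain homologous to $g$. Every component of $Z_r$ contains such a vertex, so $\sigma_r$ preserves the augmentation.

A finite subgroup $H$ fixes a vertex $z$ of some $Z_r$. Then $\sigma_r(z)$ is an $H$-invariant $0$-chain of $Z_1$ whose coefficients sum to $1$. The sizes of the $H$-orbits of vertices of $Z_1$ thus have greatest common divisor $1$. So $|H|$ divides the least common multiple of the orders of the vertex stabilizers of $Z_1$, which gives the bound.

Let $d=\dim Z_1$. Since $Z$ is $H$-contractible, $C_*(Z)^H$ resolves $\ZZ$ for every finite $H$. Hence the inclusion $C_*(Z_r)\to C_*(Z)$ is $\Gamma$-chain homotopic to $\sigma_r$. By finite generation, the homotopy takes values in some $C_*(Z_{r'})$.

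Now let $L=N_\Gamma(H)/H$, and let $M$ be a $\ZZ L$-module that is projective over all finite subgroups. The complex $C_*(Z/H)\otimes M$ is a projective resolution of $M$. It is the union of the subcomplexes $F_r=C_*(Z_r/H)\otimes M$, which are degreewise direct summands. Up to homotopy, $F_r\to F_{r'}$ factors through the $d$-dimensional complex $F_1$. So for any module $M'$ and any $i>d$, the inverse system $H^i(\Hom_L(F_r,M'))$ is pro-zero. The Milnor sequence gives $\Ext^i_{\ZZ L}(M,M')=0$ for $i>d+1$. Thus $L$ satisfies $b(d+1)$, and L\"uck's theorem applies.
\end{proof}

\section{The Main Theorem}

An $\mathcal{EZ}$-{\it structure} on $\Gamma$ is a proper cocompact action on a space $E$ with a compactification $X$ satisfying conditions 1 and 3, such that $X$ is an absolute retract and $X-E$ is a $\mathcal{Z}$-set. Farrell and Lafont introduced this notion for torsion free groups~\cite{fl}; see~\cite[Definition 6.1]{gm} for the general case. The definition says nothing about fixed sets, but Theorem A applies to it directly.

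\begin{coro}\label{ez}
Every group with an $\mathcal{EZ}$-structure, with or without torsion, has a $\gamma$-element.
\end{coro}

Cocompactness cannot be omitted from Theorem A. For any countable $\Gamma$, the one point compactification of $\Gamma\times[0,\infty)$ satisfies conditions 1, 2 and 3.

\subsection{The Proof}

Let $\Omega\subset\{0,1\}^{\Gamma\times\Gamma}$ be the space of linear orders on the set $\Gamma$, with the action by left translation. It is compact, metrizable and totally disconnected. If $H$ is a finite subgroup, then taking the least element of $H$ is an $H$-map $\Omega\to H$. Therefore
\begin{equation}\label{free}
\Omega\cong H\times\Omega_H
\end{equation}
as an $H$-space, for a compact totally disconnected space $\Omega_H$. Put $B=P\otimes C(\Omega)\in\CI$.

\begin{lem}\label{constants}
The inclusion of the constant functions induces an isomorphism
\[ K_*(B\rtimes\Gamma)\to K_*\big((B\otimes C(X))\rtimes\Gamma\big). \]
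\end{lem}

\begin{proof}
Replace $P$ by a variable object of $KK^\Gamma$. Both sides are homological functors that commute with countable direct sums. By Lemma~\ref{length} and Proposition~\ref{finite}, it is enough to treat $C_0(\Gamma/H)$ with $H$ finite. By Green's imprimitivity theorem and~\eqref{free}, the map is then $K^*(\Omega_H)\to K^*(\Omega_H\times X)$. This is an isomorphism, because $\tilde K^*(X)=0$ and $\Omega_H$ is an inverse limit of finite sets.
\end{proof}

The passage from boundary data to a Kasparov cycle in the following proof is adapted from~\cite{em2}.

\begin{proof}[Proof of Theorem A]
For a $\Gamma$-$C^*$-algebra $A$, there is a natural isomorphism $(A\otimes C_0(\Gamma))\rtimes\Gamma\cong A\otimes\mathcal{K}(\ell^2\Gamma)$. Restriction along $g\mapsto gx_0$ therefore gives a natural map
\[ o_A:K_0\big((A\otimes C_0(E))\rtimes\Gamma\big)\to K_0(A). \]
A cut-off function on $Z_1$ defines a projection $p\in C_0(Z_1)\rtimes\Gamma$. Its restriction along an orbit map has rank one, so $o_\CC(f^*[p])=1$. Since $C_0(Z_1)\in\CI$, the class $[p]$ lifts along $\D$ to $K_0((P\otimes C_0(Z_1))\rtimes\Gamma)$. Pull the lift back by $f$ and apply $P\to B$. This gives a class
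\[ \xi\in K_0\big((B\otimes C_0(E))\rtimes\Gamma\big). \]
Let $b=o_B(\xi)\in K_0(B)$. Let $d\in KK(B,\CC)$ be the product of $\D$ with evaluation at some point of $\Omega$. By naturality, $d_*(b)=1$. In view of Theorem~\ref{criterion} and Proposition~\ref{finite}, it remains to lift $b$ to $KK^\Gamma(\CC,B)$.

Let $\Gamma$ act on the Hilbert $B$-module $\ell^2(\Gamma)\otimes B$ by $(s\zeta)(g)=s\cdot\zeta(gs)$. Define a representation $\pi$ of $(B\otimes C(X))\rtimes\Gamma$ on this module by
\[ (\pi(F)\zeta)(g)=\big(g^{-1}\cdot F(gx_0)\big)\zeta(g),\qquad (\pi(h)\zeta)(g)=\zeta(h^{-1}g), \]
for $F\in C(X,B)$ and $h\in\Gamma$. The operators $\pi(h)$ are $\Gamma$-invariant. For $s\in\Gamma$, the operator $s(\pi(F))-\pi(F)$ is diagonal, with entries
\[ g^{-1}\cdot\big(F(gsx_0)-F(gx_0)\big). \]
It is compact by~\eqref{small}, and it is zero if $F$ is constant. On $(B\otimes C_0(E))\rtimes\Gamma$ the representation takes values in the compact operators and induces $o_B$.

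Let $\mathcal{H}$ be the direct sum of countably many copies of this module, and let $\pi$ act on the first copy. Let $\mathcal{K}$ be the algebra of compact operators on $\mathcal{H}$. Let $\mathcal{D}$ be the algebra of adjointable operators $T$ with $s(T)-T\in\mathcal{K}$ for all $s$, and let $\mathcal{D}_0\subset\mathcal{D}$ consist of the invariant operators. An Eilenberg swindle gives $K_*(\mathcal{D}_0)=0$. We have seen that $\pi$ takes values in $\mathcal{D}$ and maps $B\rtimes\Gamma$ into $\mathcal{D}_0$.

By Lemma~\ref{constants}, the image of $\xi$ in $K_0((B\otimes C(X))\rtimes\Gamma)$ comes from $K_0(B\rtimes\Gamma)$. Hence $b\in K_0(\mathcal{K})$ maps to zero in $K_0(\mathcal{D})$. So $b$ is the index of a unitary matrix over $\mathcal{D}/\mathcal{K}$. A lift $T\in M_n(\mathcal{D})$ of this matrix is unitary and $\Gamma$-invariant modulo compact operators. It defines a class $\eta\in KK^\Gamma(\CC,B)$ with underlying class $b$.
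\end{proof}

\subsection{Quasi-Isometry Invariance}

For any countable group, Emerson and Meyer~\cite{em1,em2} identify the coarse co-assembly map $K_{*+1}(\mathfrak{c}^{\mathrm{red}}(\Gamma))\to KX^*(\Gamma)$ with
\[ \D^*:KK_*^\Gamma(\CC,C_0(\Gamma))\to KK_*^\Gamma(P,C_0(\Gamma)). \]
The first map depends only on the coarse equivalence class of $\Gamma$. The second is an isomorphism exactly when $KK_*^\Gamma(N,C_0(\Gamma))=0$.

\begin{proof}[Proof of Theorem B]
Let $\eta$ be a left inverse of $\D$. Then $\eta\otimes 1_{C_0(\Gamma)}$ is invertible, and its composite with any morphism $N[j]\to C_0(\Gamma)$ factors through $P\otimes N[j]\cong 0$. So the co-assembly map is an isomorphism. This direction, which is due to Emerson and Meyer, needs no finiteness assumption. Thus the last sentence of the theorem follows from the converse.

Suppose that $\EG$ is finite and $KK_*^\Gamma(N,C_0(\Gamma))=0$. Let $\mathcal{F}\subset\mathcal{T}$ be the triangulated subcategories generated by $C_0(\Gamma)$ and by all $C_0(\Gamma/H)$ with $H$ finite, respectively. Then $P\in\mathcal{T}$ by Lemma~\ref{length}. For $Q\in\mathcal{T}$, the functor $KK^\Gamma(Q,-)$ commutes with countable direct sums.

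Consider the objects $A$ such that every morphism from an object of $\mathcal{T}$ to $A$, of any degree, factors through an object of $\mathcal{F}$. They form a triangulated subcategory~\cite[proof of Lemma 2.3]{neeman}, which contains every countable sum of copies of $C_0(\Gamma)$. By~\eqref{free},
\[ C_0(\Gamma/H)\otimes C(\Omega)\cong C_0(\Gamma)\otimes C(\Omega_H) \]
is such a sum in $KK^\Gamma$. So this subcategory contains $B=P\otimes C(\Omega)$, and the canonical morphism $u:P\to B$ factors through some $F\in\mathcal{F}$. Since $KK^\Gamma_*(N,F)=0$, there is $\eta\in KK^\Gamma(\CC,B)$ with $\eta\D=u$. For $d$ as in the previous proof, $d\eta\D=\D$ in $KK$. As $\D$ is invertible in $KK$, we get $d\eta=1$, and Theorem~\ref{criterion} applies.
\end{proof}

\section{Compactifications without Equivariance}

\subsection{Expanders}

Say that $\Gamma$ {\it contains an expander} if there are finite connected graphs with vertex sets $\Theta_j\subset\Gamma$ such that
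\begin{enumerate}
\item[(i)] $|\Theta_j|\to\infty$;
\item[(ii)] one finite subset of $\Gamma$ contains $v'v^{-1}$ for all adjacent vertices $v,v'$;
\item[(iii)] for some $\epsilon>0$, all the Laplacians $\Delta_j$ have spectrum in $\{0\}\cup[\epsilon,\infty)$.
\end{enumerate}
This property passes to overgroups. By work of Gromov, Sapir~\cite{sapir} and Osajda~\cite[\S3]{osajda}, some group $G$ with a finite classifying space contains an expander. (A coarse embedding of an expander can be made injective by passing to $G\times\ZZ$.)

The ghost projection and the mapping cone below come from Higson, Lafforgue and Skandalis~\cite{hls}. Dranishnikov~\cite{dran} showed earlier that expanders obstruct the Lipschitz cohomology approach to the Novikov conjecture; see also~\cite{willett} for their effect on co-assembly. What we add is a divisibility argument that rules out every splitting, natural or not.

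\begin{prop}\label{expander}
If $\Gamma$ contains an expander, then $\mu_C$ is not split injective for some separable $\Gamma$-$C^*$-algebra $C$. In particular, $\Gamma$ has no $\gamma$-element.
\end{prop}

\begin{proof}
Let $R\subset\prod_j M_{2^j}$ consist of the sequences that converge in the UHF algebra $M_{2^\infty}$. It is separable and contains $R_0=\bigoplus_j M_{2^j}$, and $K_0(R)/K_0(R_0)=\ZZ[1/2]$.

Let $I=\bigoplus_j C_0(\Gamma)\otimes M_{2^j}$, and regard $\Delta_j$ as an element of $C_0(\Gamma)\rtimes\Gamma=\mathcal{K}(\ell^2\Gamma)$. By (ii), there is a separable invariant subalgebra $A\subset\prod_j C_0(\Gamma)\otimes M_{2^j}$ containing $I$ such that
\[ A\rtimes_r\Gamma\subset\prod_j\mathcal{K}(\ell^2\Gamma)\otimes M_{2^j} \]
contains $(\Delta_j\otimes 1)$ and $(1_{\Theta_j}\otimes a_j)$ for all $(a_j)\in R$. Let $p_j$ be the projection onto the constant functions on $\Theta_j$. By (iii) and functional calculus, $\sigma(a)=(p_j\otimes a_j)$ defines a $*$-homomorphism $\sigma:R\to A\rtimes_r\Gamma$.

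Let $q:A\to A/I$ be the quotient map. The conditional expectation of $\sigma(1)$ is $(|\Theta_j|^{-1}1_{\Theta_j}\otimes 1)$, which lies in $I$ by (i). The conditional expectation on $(A/I)\rtimes_r\Gamma$ is faithful, so $(q\rtimes_r\Gamma)\circ\sigma=0$. Let $C$ be the mapping cone of $q$. Then $C\rtimes_r\Gamma$ is the mapping cone of $q\rtimes_r\Gamma$, and we may view $\sigma$ as the map $a\mapsto(\sigma(a),0)$ into it.

The ideal $I\subset C$ has equivariantly contractible quotient, and $K_*^{top}(\Gamma;-)$ has long exact sequences for all extensions~\cite{em1}. Also, $\mu_I$ is an isomorphism. So the image $L$ of $\mu_C$ in degree zero is the image of $K_0(I\rtimes_r\Gamma)$. Taking ranks in each coordinate gives a homomorphism
\[ \tau:K_0(C\rtimes_r\Gamma)\to\prod_j\ZZ\qquad\text{with}\qquad\tau(L)=\bigoplus_j\ZZ. \]

Suppose that there is a projection $r$ of $K_0(C\rtimes_r\Gamma)$ onto $L$. Since $\sigma(R_0)\subset I\rtimes_r\Gamma$, the map $\tau(1-r)\sigma_*$ factors through $\ZZ[1/2]$. It is therefore zero, because $\prod_j\ZZ$ has no non-zero element that is divisible by all powers of $2$. But its value on $[1]$ differs from the sequence $(2^j)$ in only finitely many places. This is a contradiction.
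\end{proof}

\subsection{The Reflection Group Trick}

We construct a closed aspherical manifold that has a covering homeomorphic to $\mathbb{T}^{n-1}\times\RR$, and use this covering to compactify. All manifolds are second countable.

\begin{lem}\label{union}
Let $O$ be an $n$-manifold without boundary, $n\geq 5$, that is the union of open sets $O_0\subset O_1\subset\cdots$. Suppose that each $A_m=O_m-O_{m-1}$ is an $n$-dimensional submanifold with locally flat boundary, with $\inte A_m\cong\RR^n$ and $\partial A_m\cong\RR^{n-1}$. Then $O$ is homeomorphic to $O_0$.
\end{lem}

\begin{proof}
By the half-space recognition theorem of Cantrell and Stallings~\cite[\S9]{cks}, a manifold of dimension $n\geq 4$ with interior $\RR^n$ and boundary $\RR^{n-1}$ is homeomorphic to $\RR^{n-1}\times[0,\infty)$. So $O_m$ is obtained by adding an open collar to the manifold with boundary $O_{m-1}\cup\partial A_m$. By the collar theorem, for every compact $K_m\subset O_{m-1}$ there is a homeomorphism $g_m:O_{m-1}\to O_m$ that is the identity on $K_m$. Choose the $K_m$ inductively so that they increase, their interiors exhaust $O$, and $K_{m+1}$ contains the image under $g_m\cdots g_1$ of the $m$-th set of a fixed compact exhaustion of $O_0$. Then the composites $g_m\cdots g_1$ are eventually constant on every compact set, and their limit is a homeomorphism $O_0\to O$.
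\end{proof}

\begin{prop}\label{davis}
Let $G$ have a finite classifying space. There is a closed aspherical $n$-manifold, with fundamental group $\Gamma$ and universal cover $U$, such that $G$ is a retract of $\Gamma$ and $U/\Lambda\cong\mathbb{T}^{n-1}\times\RR$ for some subgroup $\Lambda\leq\Gamma$.
\end{prop}

\begin{proof}
Let $V_0$ be a regular neighborhood of a finite $BG$ in $\RR^{n-1}$, with $n\geq 5$, and let $V_1=V_0\times[0,1]$. The interior of the universal cover $\tilde V_1$ is the product of a contractible open manifold with $\RR$, so it is homeomorphic to $\RR^n$ by Stallings~\cite{stallings}. Let $V$ be a boundary connected sum of $\mathbb{T}^{n-1}\times[0,1]$ and $V_1$. It is aspherical, and $\pi=\pi_1V=\Lambda*G$ with $\Lambda=\ZZ^{n-1}$.

The universal cover $\tilde V$ is a tree of copies of $\RR^{n-1}\times[0,1]$ and $\tilde V_1$, glued along disks. The quotient $\tilde V/\Lambda$ is a tree of such pieces together with one copy of $\mathbb{T}^{n-1}\times[0,1]$. Adding the pieces one at a time and using Lemma~\ref{union}, we get
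\begin{equation}\label{chamber}
\inte\tilde V\cong\RR^n,\qquad \inte\tilde V/\Lambda\cong\mathbb{T}^{n-1}\times\RR.
\end{equation}

We apply the reflection group trick of Davis~\cite{davis83}, \cite[Chapter 11]{davis}. Choose a flag PL triangulation of $\partial V$, lift it to $\partial\tilde V$, and let $W$ be the right-angled Coxeter group of the lifted complex. For $x\in\partial\tilde V$, let $T(x)$ be the set of vertices at which the barycentric coordinate of $x$ is largest. For $x\in\inte\tilde V$, let $T(x)=\emptyset$. Define
\[ U=(W\times\tilde V)/\!\sim,\qquad (w,x)\sim(wv,x)\ \text{ for } v\in W_{T(x)}. \]
This is a contractible PL manifold. Near $[w,x]$, the chambers $wv\tilde V$ with $v\in W_{T(x)}$ are arranged like the products of the orthants of $\RR^{T(x)}$ with $\RR^{n-|T(x)|}$. The group $W\rtimes\pi$ acts properly and cocompactly on $U$. Let $\Gamma$ be the kernel of the map from $W\rtimes\pi$ to the $\ZZ/2$-vector space on the vertices of $\partial V$ that kills $\pi$ and sends each generator of $W$ to its image vertex. Then $\Gamma$ acts freely and cocompactly. It contains $\pi$ and retracts onto $\pi$, and hence onto $G$.

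For $w\in W$, let $\In(w)$ be the set of generators $s$ with $\ell(ws)<\ell(w)$. If $w\neq 1$, this set spans a non-empty simplex. Put
\[ A_w=\{[w,x] \mid T(x)\subset\In(w)\}. \]
Each coset $wW_{T(x)}$ has a unique longest element, so the sets $A_w$ partition $U$. We have $A_1=\inte\tilde V$. For $w\neq 1$, the set $A_w$ is a manifold whose interior is a copy of $\inte\tilde V$. Its boundary is the interior of a regular neighborhood of the simplex $\In(w)$ in $\partial\tilde V$, which is homeomorphic to $\RR^{n-1}$. Near a boundary point, $A_w$ is one closed orthant of the local model. The remaining nearby points lie in sets $A_{w'}$, where $w'$ is a {\it predecessor} of $w$, that is, a proper initial segment of a reduced word for $w$.

The group $\Lambda$ permutes the sets $A_w$ and preserves the predecessor relation. It acts freely on $W-\{1\}$, since an element fixing $w$ stabilizes the simplex $\In(w)$. Each $w$ has finitely many predecessors. We can therefore list the $\Lambda$-orbits in $W$, starting with $\{1\}$, so that the orbit of $w$ comes after those of its predecessors. Let $O_m\subset U/\Lambda$ be the image of the sets $A_w$ for $w$ in the first $m+1$ orbits. By the local description, $O_m$ is open and $O_m-O_{m-1}$ is a copy of some $A_w$ with locally flat boundary. Lemma~\ref{union} and~\eqref{chamber} give $U/\Lambda\cong O_0\cong\mathbb{T}^{n-1}\times\RR$.
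\end{proof}

The slow reparametrization in the next proof follows the idea used by Guilbault, Healy and Pietsch for semidirect products with $\ZZ$~\cite{ghp}.

\begin{proof}[Proof of Theorem C]
Take $\Gamma$, $\Lambda$ and $U$ from Proposition~\ref{davis}. Identify $U$ with $\RR^{n-1}\times\RR$, so that $\Lambda$ acts by a lattice of translations of the first factor. Let $K\subset U$ be compact and connected, such that the translates of its interior cover $U$. For each $a$, only finitely many cosets $\Lambda g$ have the property that $gK$ meets $\RR^{n-1}\times[-a,a]$. So there is a strictly increasing continuous function $\rho$ on $[0,\infty)$, with $\rho(a)\geq(a+2)^2$, such that
\[ |x-x'|\leq\rho(|t|)\quad\text{and}\quad |t'|\leq\rho(|t|) \]
whenever $u=(x,t)$ and $u'=(x',t')$ lie in one translate $gK$.

Write $\rho^j$ for the $j$-th iterate of $\rho$. Let $\psi$ be the piecewise linear homeomorphism of $[0,\infty)$ that interpolates the values $\psi(\rho^j(0))=j$. Then $\psi(a)\leq a$ and $\psi(\rho(a))\leq\psi(a)+2$. Define a homeomorphism $\Phi:U\to\RR^n$ by
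\[ \Phi(x,t)=\Big(\sqrt{\psi(|x|)}\,\frac{x}{|x|},\ \operatorname{sgn}(t)\,\psi(|t|)\Big). \]

Let $u,u'\in gK$. If $t$ and $t'$ have the same sign, then the last coordinates of $\Phi(u)$ and $\Phi(u')$ differ by at most $2$. Otherwise $gK$ meets $\RR^{n-1}\times 0$, so $|t|,|t'|\leq\rho(0)$, and the same bound holds. For the first components there are two cases.

If $|x|\geq\rho^2(|t|)$, then $|x-x'|\leq\sqrt{|x|}\leq|x|/2$. So $\psi(|x|)$ and $\psi(|x'|)$ differ by at most $2$, and the unit vectors $x/|x|$ and $x'/|x'|$ differ by at most $2/\sqrt{|x|}$. The first components then differ by at most $4$. If $|x|\leq\rho^2(|t|)$, then $|x'|\leq\rho^3(|t|)$, and both first components have norm at most $\sqrt{\psi(|t|)+6}$. In all cases,
\begin{equation}\label{sublinear}
|\Phi(u)-\Phi(u')|\leq 6+2\sqrt{|\Phi(u)|+6}.
\end{equation}

Use $\Phi$ to identify $U$ with the interior of the radial compactification $X=\mathbb{D}^n$ of $\RR^n$. By~\eqref{sublinear}, the diameter of $gK$ in $X$ tends to zero as $g\to\infty$. Every compact subset of $U$ lies in a connected finite union of translates of $K$, so condition 3 holds. If $G$ contains an expander, then so does $\Gamma$, and Proposition~\ref{expander} gives the second assertion.
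\end{proof}

The pair $(\mathbb{D}^n,S^{n-1})$ is a $\mathcal{Z}$-structure on $\Gamma$. When $G$ contains an expander, $\Gamma$ has no $\mathcal{EZ}$-structure, by Corollary~\ref{ez} and Proposition~\ref{expander}.

Engel, Wulff and Zeidler~\cite[\S1]{ewz} ask whether the fundamental group of a closed aspherical manifold has a $\gamma$-element if the universal cover is stably hypereuclidean. Our manifold can be constructed smoothly~\cite[\S17]{davis83}. Compose $\Phi$ with $y\mapsto\log(1+|y|)\,y/|y|$. By~\eqref{sublinear}, the resulting homeomorphism maps the sets $gK$ to sets of uniformly bounded diameter. It is therefore at bounded distance from a Lipschitz map, which is proper and has degree one. So $U$ is hypereuclidean, and the answer is negative.

Finally, consider trivial coefficients. The map $K_*(BG)\to K_*(B\Gamma)$ is split injective, and assembly is natural for the inclusion $G\leq\Gamma$. So if $\mu_\CC$ is split injective for $\Gamma$, then it is split injective for $G$. This gives the following equivalence.

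\begin{coro}
The map $\mu_\CC$ is split injective for all groups with a finite classifying space if and only if it is split injective for those whose universal cover has a contractible metrizable compactification, not necessarily equivariant, that is small at infinity.
\end{coro}

We do not know whether these two statements are true. The group constructed in~\cite{openai} is not known to be finitely presented, so it does not decide the matter.

\begin{thebibliography}{99}

\bibitem{bestvina} M. Bestvina, {\it Local homology properties of boundaries of groups}, Michigan Math. J. 43 (1996).

\bibitem{bredon} G. Bredon, {\it Introduction to compact transformation groups}, Academic Press, 1972.

\bibitem{bunke} U. Bunke, {\it $K$-theory of crossed products via homotopy theory}, preprint, 2023.

\bibitem{bel} U. Bunke, A. Engel and M. Land, {\it A stable $\infty$-category for equivariant $KK$-theory}, arXiv:2102.13372.

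\bibitem{cks} J. Calcut, H. King and L. Siebenmann, {\it Connected sum at infinity and Cantrell-Stallings hyperplane unknotting}, Rocky Mountain J. Math. 42 (2012).

\bibitem{cp} G. Carlsson and E. K. Pedersen, {\it Controlled algebra and the Novikov conjectures for $K$- and $L$-theory}, Topology 34 (1995).

\bibitem{cekn} S. Chakraborty, S. Echterhoff, J. Kranz and S. Nishikawa, {\it $K$-theory of noncommutative Bernoulli shifts}, Math. Ann. 388 (2024).

\bibitem{davis83} M. Davis, {\it Groups generated by reflections and aspherical manifolds not covered by Euclidean space}, Ann. of Math. 117 (1983).

\bibitem{davis} M. Davis, {\it The geometry and topology of Coxeter groups}, Princeton University Press, 2008.

\bibitem{dran} A. Dranishnikov, {\it Lipschitz cohomology, Novikov conjecture, and expanders}, Proc. Steklov Inst. Math. 247 (2004).

\bibitem{em1} H. Emerson and R. Meyer, {\it A descent principle for the Dirac-dual-Dirac method}, Topology 46 (2007); arXiv:math/0405388.

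\bibitem{em2} H. Emerson and R. Meyer, {\it Coarse and equivariant co-assembly maps}, in $K$-theory and noncommutative geometry, Eur. Math. Soc., 2008; arXiv:math/0611610.

\bibitem{ewz} A. Engel, C. Wulff and R. Zeidler, {\it Slant products on the Higson-Roe exact sequence}, Ann. Inst. Fourier 71 (2021); arXiv:1909.03777.

\bibitem{fl} F. T. Farrell and J.-F. Lafont, {\it EZ-structures and topological applications}, Comment. Math. Helv. 80 (2005).

\bibitem{ghp} C. Guilbault, B. Healy and B. Pietsch, {\it Group boundaries for semidirect products with $\ZZ$}, arXiv:2109.12208.

\bibitem{gm} C. Guilbault and M. Moran, {\it Proper homotopy types and $\mathcal{Z}$-boundaries of spaces admitting geometric group actions}, arXiv:1707.07760.

\bibitem{higson} N. Higson, {\it Bivariant $K$-theory and the Novikov conjecture}, Geom. Funct. Anal. 10 (2000).

\bibitem{hls} N. Higson, V. Lafforgue and G. Skandalis, {\it Counterexamples to the Baum-Connes conjecture}, Geom. Funct. Anal. 12 (2002).

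\bibitem{luck} W. L\"uck, {\it The type of the classifying space for a family of subgroups}, J. Pure Appl. Algebra 149 (2000).

\bibitem{meyer} R. Meyer, {\it Equivariant Kasparov theory and generalized homomorphisms}, $K$-Theory 21 (2000).

\bibitem{mn} R. Meyer and R. Nest, {\it The Baum-Connes conjecture via localisation of categories}, Topology 45 (2006).

\bibitem{neeman} A. Neeman, {\it The connection between the $K$-theory localization theorem of Thomason, Trobaugh and Yao and the smashing subcategories of Bousfield and Ravenel}, Ann. Sci. \'Ecole Norm. Sup. 25 (1992).

\bibitem{np} S. Nishikawa and N. Petrosyan, {\it Dehn fillings, equivariant homology, and the Baum-Connes conjecture}, arXiv:2509.15070.

\bibitem{openai} OpenAI, {\it A torsion-free counterexample to reduced Baum-Connes injectivity}, preprint, September 2026, github.com/openai/math.

\bibitem{osajda} D. Osajda, {\it Small cancellation labellings of some infinite graphs and applications}, Acta Math. 225 (2020).

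\bibitem{ros} D. Rosenthal, {\it Split injectivity of the Baum-Connes assembly map}, arXiv:math/0312047.

\bibitem{sapir} M. Sapir, {\it A Higman embedding preserving asphericity}, J. Amer. Math. Soc. 27 (2014).

\bibitem{stallings} J. Stallings, {\it The piecewise-linear structure of Euclidean space}, Proc. Cambridge Philos. Soc. 58 (1962).

\bibitem{willett} R. Willett, {\it Some `homological' properties of the stable Higson corona}, J. Noncommut. Geom. 7 (2013).

\end{thebibliography}

\end{document}
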